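\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathbb D}
\newcommand{\I}{\mathbb I}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\p}{\mathfrak p}
\newcommand{\oo}{\mathfrak o}
\newcommand{\kk}{\mathbf k}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sP}{\mathsf P}
\newcommand{\bn}{\bar n}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}

\title{Weyl and Burgess bounds for the triple product $L$-function in level aspect}
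\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the central value of a cuspidal triple product $L$-function over a number field, with two representations fixed and the third arbitrary. We obtain the Burgess bound for every squarefull conductor. We obtain the Weyl bound for cubes, for powers of a fixed prime and for squares of smooth squarefree ideals. For general conductors the saving is $25/192$, and for smooth conductors it exceeds $1/7$. The bounds are unconditional, allow joint ramification and nontrivial central characters, and have the Weyl exponent in the archimedean conductor.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $F$ is a number field and $\pi_1,\pi_2,\pi_3$ are unitary cuspidal automorphic representations of $\GL_2(\A_F)$ whose central characters have product $1$. We write $L(\Pi,s)$ for the finite part of the $L$-function of $\Pi=\pi_1\otimes\pi_2\otimes\pi_3$. Only $\pi_3$ varies. Let $\cN=\prod_v\p_v^{c_v}$ be its conductor, $N=\Nm\cN$, and $C=C_\infty N=\prod_vC_v$ its analytic conductor. The analytic conductor of $\Pi$ has size $C^4$. Up to $C^\epsilon$, the convexity, Burgess and Weyl bounds for $L(\Pi,1/2)$ are therefore $C$, $C^{3/4}$ and $C^{2/3}$.

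Venkatesh \cite{Ve} and Woodbury \cite{Wo} broke convexity for prime $\cN$. Hu \cite{Hu} treated every $\cN$ and proved, for bounded $C_\infty$,
\begin{equation}\label{old}
L(\Pi,1/2)\ll N^{1-1/12}.
\end{equation}
His argument gives any saving below $225/2624$. The reciprocity method of Zacharias \cite{Za} and Miao \cite{Mi} gives the same saving, and $25/192$ if $\pi_1,\pi_2$ satisfy the Ramanujan conjecture.

Stronger bounds are known in special cases over $\mathbb Q$. For bounded level, the Weyl bound in $C_\infty$ was proved by Blomer, Jana and Nelson \cite{BJN} in level one, and by Adve et al.\ \cite{ABK} for $\pi_1,\pi_2$ holomorphic of equal weight and $\pi_3$ a Maass form. In the level aspect, the work closest to ours is that of Miao and Zhang \cite{MZ}. They take holomorphic forms of levels $1,1,p^3$ and large weights $k,k,2k$, and obtain $p^{2+7/32+\epsilon}$. Under the Ramanujan conjecture this becomes the Weyl bound.

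To describe our result, put $q_v=\Nm\p_v$ and
\begin{equation}\label{defW}
\cW=C_\infty^{2/3}\prod_{v\mid\cN}q_v^{\frac12\lceil 4c_v/3\rceil},\qquad
\cN_j=\prod_{c_v=j}\p_v,\qquad N_j=\Nm\cN_j .
\end{equation}
Theorem \ref{main} asserts that for every $\pi_3$
\begin{equation}\label{new}
L(\Pi,1/2)\ll C^\epsilon\,\cW\,N_1^{-25/192},
\end{equation}
with further savings when $\cN_1$ or $\cN_2$ factors. Call an ideal smooth if its prime factors have norm $C^{o(1)}$. The theorem has the following consequences, with no restriction on $C_\infty$.
\begin{enumerate}
\item The Weyl bound $C^{2/3+\epsilon}$ holds if $\cN$ is a cube, or is supported on a fixed finite set of primes, or is the square of a smooth squarefree ideal. It also holds for coprime products of such ideals.
\item The bound $C_\infty^{2/3+\epsilon}N^{3/4+\epsilon}$ holds for every squarefull $\cN$.
\item The bound $C_\infty^{2/3+\epsilon}N^{6/7}$ holds for every smooth $\cN$.
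\item The bound $C_\infty^{2/3+\epsilon}N^{1-25/192+\epsilon}$ holds for every $\cN$.
\end{enumerate}
We do not prove the Weyl bound for all $\pi_3$. For the square of a large prime we reach only the Burgess exponent. For prime conductor the only gain in $N$ is the removal of the Ramanujan hypothesis on $\pi_1,\pi_2$. This step uses Rankin--Selberg theory, as does a similar step of Humphries and Yang \cite{HY}.

As in \cite{Ve,Hu}, Ichino's formula reduces the problem to an upper bound for a period and lower bounds for local integrals. At the ramified finite places we keep Hu's test vectors, but we cut the period into pieces before applying Cauchy--Schwarz. A vector of $\pi_{3,v}$ whose Kirillov function is supported on a ball of relative volume $C_v^{-1/3}$ is an eigenvector for both an upper and a lower unipotent subgroup. Invariance of the period transfers one localization to $\pi_1$ and the other to $\pi_2$. This saves $C_v^{1/3}$, provided that the localized vectors have $L^4$ norm comparable to their $L^2$ norm. We prove that they do, by combining Fefferman's $L^4$ argument for the parabola \cite{Fe} with induction on scales. When $c_v\equiv2\pmod 3$ an operator norm over the residue field saves a further $q_v^{1/2}$.

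The idea that $L^4$ norms in a fixed representation govern the Weyl exponent goes back to Bernstein and Reznikov \cite{BR}. Test vectors specified in the Kirillov model, and the regrouping of a product of four forms, are taken from \cite{Ve,MV}. For $c_v=2$ we need Deligne's theorem, as do the cubic moments in \cite{CI,PY}. The use of a factorization of the conductor is modelled on Heath-Brown \cite{HB}.

Section 2 collects the tools. Section 3 bounds the period, Section 4 treats the local integrals, and Section 5 combines the two. The $L^4$ estimate is proved in the appendix.

\section{Notation and preliminary results}

\subsection{Conventions}
Put $\theta=7/64$. By \cite{BB}, every local component of a unitary cuspidal representation of $\GL_2$ has exponents at most $\theta$ in absolute value. Implied constants may depend on $F,\pi_1,\pi_2,\epsilon$, and $\epsilon$ may change from line to line. Losing a constant at each prime of $\cN$ costs $O(C^\epsilon)$. Let $S_0$ consist of the archimedean places, the places above $2$, and the places where $\pi_1$ or $\pi_2$ ramifies. We omit $v$ in local arguments. Write
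\[
a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad
n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\quad
\bn(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad
w=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Then $\bn(x)=wn(-x)w^{-1}$, and with $\delta=1+bx$ we have
\begin{equation}\label{comm}
\begin{split}
\bn(x)n(b)&=n(b/\delta)\diag(\delta^{-1},\delta)\,\bn(x/\delta),\\
n(b)\bn(x)&=\bn(x/\delta)\diag(\delta,\delta^{-1})\,n(b/\delta).
\end{split}
\end{equation}

At a finite place, $\oo,\p,\varpi,\kk,q$ denote the integers, the maximal ideal, a uniformizer, the residue field and its size. Let $K=K(0)=\GL_2(\oo)$, and let $K(m)$ be the principal congruence subgroup modulo $\p^m$. Both $\oo$ and $K$ have volume $1$. We take $\psi$ trivial on $\oo$ but not on $\p^{-1}$, and put $\psi_0(x)=\psi(x/\varpi)$ for $x\in\kk$.

At an archimedean place, $d=[F_v:\mathbb R]$ and $|\cdot|$ is the ordinary absolute value. We take $\psi=e^{\ell}$ with $\ell(x)=2\pi i\tr_{F_v/\mathbb R}x$, the self-dual measure $dy$, and $d^\times y=dy/|y|^d$. The generators of $t\mapsto n(tb)$ and $t\mapsto\bn(tb)$ are $E_b$ and $\bar E_b$.

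\subsection{The triple product formula}
We may assume $L(\Pi,1/2)\ne0$. By Harris and Kudla \cite{HK} there is a quaternion algebra $\D$ such that
\[
\I(f_1,f_2,f_3)=\int_Xf_1f_2f_3,\qquad X=Z(\A)\D^*(F)\backslash\D^*(\A),
\]
is not identically zero on the Jacquet--Langlands transfers $\pi_i^\D$. We give $X$ volume $1$ and write $gf$ for right translation. Locally, a nonzero invariant trilinear form exists for exactly one quaternion algebra \cite{Pr,Lo}. The algebra $\D$ splits outside $S_0$, so there are finitely many possibilities for it.

Let $S$ consist of $S_0$ and the primes of $\cN$. Let $f_i=\otimes u_{i,v}$ be unit vectors, locally and globally, which are spherical outside $S$. Ichino's formula \cite{Ic}, extended to smooth vectors by continuity, gives
\[
|\I(f_1,f_2,f_3)|^2\asymp\frac{L^S(\Pi,1/2)}{\prod_iL^S(\pi_i,\mathrm{Ad},1)}\prod_{v\in S}I_v,\qquad
I_v=\int_{F_v^*\backslash\D_v^*}\prod_{i=1}^3\ip{gu_{i,v},u_{i,v}}\,dg .
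\]
Each omitted finite Euler factor is bounded above and below, because $3\theta<1/2$. Also $L(\pi_3,\mathrm{Ad},1)\ll C^\epsilon$ by \cite{Li}. Hence
\begin{equation}\label{ichino}
|L(\Pi,1/2)|\prod_{v\in S}|I_v|\ll C^\epsilon|\I(f_1,f_2,f_3)|^2 .
\end{equation}

\subsection{Spherical matrix coefficients}
Let $g$ be supported at finitely many places outside $S_0$. If $g_v\in ZKa(\varpi^{r_v})K$ with $r_v\ge0$, put $\|g\|=\prod q_v^{r_v}$. For $i=1,2$ let $\Xi_i$ be the spherical function of $\pi_i$. Macdonald's formula gives
\begin{equation}\label{macd}
|\Xi_i(a(\varpi^r))|\le(r+1)q^{-r/2}\mu^r,
\end{equation}
where $\mu\le q^\theta$ is the larger modulus of the two Satake parameters. Let $\cP$ be the projection of $L^2(X)$ onto the span of the characters.

\begin{lem}\label{gap}
Let $\xi,\zeta\in L^2(X)$ and $f,f'\in\pi_i^\D$, $i\in\{1,2\}$, be spherical where $g$ is supported. Then
\[
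\ip{g\xi,(1-\cP)\zeta}\ll\|g\|^{-1/2+\theta+\epsilon}\|\xi\|_2\|\zeta\|_2,\qquad
\|\cP(gf\cdot\overline{f'})\|_2\le2|\Xi_i(g)|\,\|f\|_2\|f'\|_2 .
\]
\end{lem}
\begin{proof}
The first bound follows from the spectral decomposition and Macdonald's formula; see \cite[Appendix A]{Hu}. In the second, a character $\chi$ contributes only if $\pi_i\otimes\chi\cong\pi_i$. There are at most four such $\chi$. They are unramified outside $S_0$, so $\ip{gf,f'\chi}=\Xi_i(g)\ip{f,f'\chi}$.
\end{proof}

\subsection{The Kirillov model for large conductor}
Let $\pi$ be a generic unitary representation of $\GL_2(F_v)$ with central character $\omega$. In its Kirillov model $u\mapsto W_u$, the inner product is that of $L^2(F_v^*)$, the element $n(b)$ multiplies by $\psi(by)$, and $a(t)W(y)=W(ty)$. The model contains $C_c^\infty(F_v^*)$. We also use the \emph{opposite} model $\widetilde W_u(y)=\omega(y)W_{wu}(-1/y)$. There $a(t)$ acts in the same way and $\bn(x)$ multiplies by $\psi(x/y)$.

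\begin{lem}\label{kirfin}
Let $v$ be finite and let $\pi$ have conductor exponent $c$. Suppose $1\le l<c/2$ and that $\omega$ is trivial on $1+\p^l$. Let $\cV_l$ be the space of Kirillov functions supported on $\oo^*$ and invariant under $1+\p^l$. Then $\mathbf 1_{\oo^*}$ is a newvector, and:
\begin{enumerate}
\item $\cV_l$ is stable under $\bn(\p^{c-l})$, which acts through characters $\bn(\varpi^cx)\mapsto\psi(\beta x)$ with $\beta\in\oo^*$;
\item if $b\in\p^{-l}$, $x\in\p^{c-l}$ and $bx\in\p^l$, then $n(b)$ and $\bn(x)$ commute on $\cV_l$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\chi$ be trivial on $1+\p^l$. Then $\pi\otimes\chi$ has conductor exponent $c$ and trivial $L$-factor. For supercuspidal $\pi$ see \cite[Proposition 3.4]{Tu}. Otherwise the hypothesis on $\omega$ forces both inducing characters to have exponent $c/2>l$, and the claim is clear. This identifies the newvector. By the local functional equation \cite{JL}, $w$ sends $\chi\mathbf 1_{\oo^*}$ to a multiple of $\omega\chi^{-1}\mathbf 1_{\varpi^{-c}\oo^*}$. Thus $w\cV_l$ consists of all $(1+\p^l)$-invariant functions on $\varpi^{-c}\oo^*$, which gives (1).

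In particular $\cV_l$ is fixed pointwise by $n(\oo)$, by $\bn(\p^c)$, and by diagonal matrices with entries in $1+\p^l$. In (2) we have $b^2x\in\oo$ and $bx^2\in\p^c$, so the claim follows from \eqref{comm}.
\end{proof}

\begin{lem}\label{kirinf}
Let $v$ be archimedean. There is $\Delta=\Delta(\pi)\in F_v$ such that in the Kirillov model
\[
\bar E_b=\ell(b\Delta/y)+\mathcal D_b .
\]
Here $\mathcal D_b$ is a second order differential operator on $F_v^*$ which is $\mathbb R$-linear in $b$ and otherwise depends only on $\omega$. For fixed $\omega$, the analytic conductor of $\pi$ is $\asymp(1+|\Delta|)^d$.
\end{lem}
\begin{proof}
Let $e,f,h$ be the standard basis of $\mathfrak{sl}_2$. The Casimir element $ef+h^2/4-h/2$ acts by a scalar $\lambda$, and we put $\Delta=-\lambda/4\pi^2$. Over $\mathbb R$, unitarity makes $\lambda$ real. Moreover $e=2\pi iy$, and $h$ differs from $2y\partial_y$ by a constant determined by $\omega$. Solving for $f$ gives the formula. Over $\mathbb C$, argue in the same way with the holomorphic and antiholomorphic copies of $\mathfrak{sl}_2$. Their Casimir eigenvalues are $\lambda$ and $\bar\lambda$ by unitarity. Finally $\lambda=s^2-1/4$, where $\pm s$ is the infinitesimal character, and the conductor is $\asymp(1+|s|)^{2d}$.
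\end{proof}

\subsection{Frequency projections}\label{secP}
At a finite place, for $h\ge1$ and $\alpha\in\oo^*$, put
\[
\sP_\alpha=q^{-h}\int_{\p^{-h}}\psi(-\alpha b)\,n(b)\,db .
\]
At an archimedean place, fix $\rho\in C_c^\infty(F_v)$ whose translates by $\mathbb Z^d$ sum to $1$, and write $\rho(y)=\int\hat\rho(b)\psi(by)\,db$. For $R\ge1$ put
\[
\sP_\alpha=R^{-d}\int\hat\rho(b/R)\psi(-\alpha b)\,n(b)\,db .
\]
These operators multiply Kirillov functions by $\mathbf 1_{\alpha+\p^h}(y)$ and $\rho(R(y-\alpha))$ respectively. Define $\bar\sP_\alpha$ by replacing $n$ with $\bn$.

\begin{prop}\label{L4}
Suppose $\D$ splits at $v$, and let $f\in\pi_i^\D$ be smooth.
\begin{enumerate}
\item If $v$ is finite and $f$ is fixed by $K(m)$, then $\|\sP_\alpha f\|_4\ll q^{(-1/2+\epsilon)h}\|f\|_4$. The constant depends only on $\epsilon$ when $m=0$ and $q$ is odd, and otherwise also on $v,m$.
\item If $v$ is archimedean and $|\alpha|\asymp1$, then $\|\sP_\alpha f\|_4\ll R^{-d/2+\epsilon}\mathcal S(f)$. Here $\mathcal S(f)=\|f\|_4+\sum_Y\|Yf\|_4$, with $Y$ running over a real basis of $\mathfrak{gl}_2(F_v)$.
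\end{enumerate}
The same bounds hold for $\bar\sP_\alpha$.
\end{prop}
The proof is given in the appendix.

\section{Upper bound for the global period}

\subsection{Test vectors}\label{test}
Choose a set of primes of $\cN$ outside $S_0$, containing all those with $c_v=1$. Let $\cM=\prod\p_v^{c_v}$ over this set, and $M=\Nm\cM$. Fix $C_*$ sufficiently large in terms of $F,\pi_1,\pi_2$. A place $v\in S_0$ is \emph{shallow} if $C_v\le C_*$. The remaining places of $S_0$, and the places outside $S_0$ dividing $\cN/\cM$, are \emph{deep}. Proposition \ref{lower} shows that $\D$ splits at the deep places.

We define unit vectors $f_i=\otimes u_{i,v}$ and an idele $\Delta$ as follows.
\begin{enumerate}
\item[(i)] If $v$ is finite and not shallow, $u_1$ and $u_3$ are the newvectors, $u_2$ is the translate of the newvector by $a(\varpi^{c(\pi_{2,v})})$, and $\Delta_v=\varpi^{-c_v}$.
\item[(ii)] If $v$ is archimedean and deep, fix an even nonnegative $W\in C_c^\infty(F_v^*)$ of norm $1$. Take $W_{u_1}=\widetilde W_{u_2}=W_{u_3}=W$ and $\Delta_v=\Delta(\pi_{3,v})$.
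\item[(iii)] If $v$ is shallow, take $\Delta_v=1$ and the vectors of Lemma \ref{shallow}.
\end{enumerate}
Thus $f_1,f_2$ lie in a fixed finite set. Put
\[
\I=\I(f_1,a(\Delta)f_2,f_3),\qquad
\eta_v=q_v^{\frac12\lceil4c_v/3\rceil-c_v},\qquad
\eta=C_\infty^{-1/3}\prod_{v\text{ finite, deep}}\eta_v .
\]
Let $S_2$ be the set of deep places outside $S_0$ with $c_v=2$, and $B=\prod_{v\in S_2}q_v$.

\begin{prop}\label{global}
\begin{enumerate}
\item Let $1\le L\le C$. Let $\cM_1,\cM_2$ be coprime divisors of $\gcd(\cM,\cN_1)$ with norms $M_1,M_2\le L^{2-4\theta}$. Then
\[
|\I|^2\ll C^\epsilon\eta\,\bigl(L^{-1}+L^2M^{-1/2+\theta}(M_1M_2)^{-\theta}\bigr).
\]
\item If $\cM$ is the square of a squarefree ideal, then $|\I|^2\ll C^\epsilon\eta\,(B^{-1/2}+M^{-1/2})$.
\end{enumerate}
\end{prop}

The proof occupies the rest of this section.

\subsection{Archimedean places}

\begin{lem}\label{arch}
There are factorizable $f_i'\in\pi_i^\D$, with the same finite components as $f_i$, such that $\|f_1'\|_4,\|f_2'\|_4,\|f_3'\|_2\le1$ and
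\[
|\I|\ll C^\epsilon C_\infty^{-1/6}|\I'|+C^{-10},\qquad \I'=\I(f_1',a(\Delta_{\rm fin})f_2',f_3').
\]
\end{lem}
\begin{proof}
Let $v$ be deep and archimedean, and take $R=|\Delta_v|^{1/3}$. Put $\Lambda(h_1,h_2,h_3)=\I(h_1,a(\Delta)h_2,h_3)$, so that $|\Lambda|\le\|h_1\|_4\|h_2\|_4\|h_3\|_2$. We have
\[
\I=\sum_{\alpha_1,\alpha_2,\alpha_3\in R^{-1}\mathbb Z^d}\Lambda(\sP_{\alpha_1}f_1,\bar\sP_{\alpha_2}f_2,\sP_{\alpha_3}f_3),
\]
and only $|\alpha_i|\asymp1$ occur. Let $|b|=1$. Differentiate the invariance of the period under $n(tb)$ and $\bn(tb/\Delta_v)$. With superscripts marking the variable acted on, we get the following identities inside $\Lambda$:
\begin{align*}
-\ell(b(\alpha_1+\alpha_3))&=(E_b-\ell(b\alpha_1))^{(1)}+E_{b/\Delta_v}^{(2)}+(E_b-\ell(b\alpha_3))^{(3)},\\
-\ell(b(\alpha_2+\alpha_3^{-1}))&=\bar E_{b/\Delta_v}^{(1)}+(\bar E_b-\ell(b\alpha_2))^{(2)}+(\bar E_{b/\Delta_v}-\ell(b/\alpha_3))^{(3)}.
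\end{align*}

We claim that the $j$-th power of each of the six operators sends its vector to one of norm $O_j(R^{-j})$. The norm is $L^4$ in the first two variables and $L^2$ in the third. For $E_b-\ell(b\alpha)$ and $\bar E_b-\ell(b\alpha)$, integrate by parts in the definition of the projection. Moving $\bar E_{b/\Delta_v}$ past $n(b')$ turns it into an element of size $O((1+|b'|)^2R^{-3})$, and $\hat\rho(b'/R)$ decays rapidly. The operator $E_{b/\Delta_v}$ is handled in the same way. By Lemma \ref{kirinf}, the last operator is $\ell(b/y-b/\alpha_3)+\mathcal D_{b/\Delta_v}$. It acts on a bump function of width $1/R$ about $\alpha_3$, and each application gains $R^{-1}+R^2/|\Delta_v|\ll R^{-1}$. This proves the claim.

Raising the identities to a high power, we may discard all terms except those with
\[
|\alpha_1+\alpha_3|\le C^\epsilon/R,\qquad|\alpha_2+\alpha_3^{-1}|\le C^\epsilon/R .
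\]
There remain $O(C^\epsilon R^d)$ terms. In each, all three vectors have norm $O(R^{-d/2+\epsilon})$, the first two by Proposition \ref{L4}. Normalizing the largest term gives the factor $C^\epsilon R^{-d/2}\asymp C^\epsilon C_v^{-1/6}$. The projections are bounded on $L^2$ and $L^4$, and operators at different places commute. So the argument applies at all deep archimedean places at once. Finally we absorb $a(\Delta_\infty)$ into $f_2'$.
\end{proof}

\subsection{Finite places}
The \emph{size} of a matrix with $r$ nonzero rows and $s$ nonzero columns is $\sqrt{rs}$ times its operator norm. Let $\nu(\cK)$ be the infimum of the total size over all ways of writing $\cK$ as a finite sum of matrices. Then $\nu$ is subadditive, is submultiplicative under tensor products, and is at most the sum of the moduli of the entries. By Cauchy--Schwarz,
\begin{equation}\label{nu}
\Bigl|\sum_{x,y}\cK(x,y)\int_X\xi_x\zeta_y\Bigr|\le\nu(\cK)\max_x\|\xi_x\|_2\max_y\|\zeta_y\|_2,
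\end{equation}
where the maxima are over the nonzero rows and columns.

\begin{defn}
A \emph{resolution} at a finite deep place $v$ is a finite identity
\[
\Lambda(u_1,a(\Delta_v)u_2,u_3)=\sum_{i,j,k}\kappa(i,j,k)\,\Lambda(U_iu_1,V_ju_2,z_k),
\]
valid for every $\GL_2(F_v)$-invariant trilinear form $\Lambda$, with the following properties. The vectors $z_k\in\pi_{3,v}$ satisfy $\sum\|z_k\|^2\le1$. The $U_i,V_j$ are compactly supported measures on $\GL_2(F_v)$. We have $\|U_if\|_4\le\|f\|_4$ for every $f\in\pi_1^\D$ with $v$-component $u_1$, and likewise for $V_j$ and $u_2$. The \emph{matrix} of the resolution is
\[
\cK_v\bigl((i,i'),(j,j')\bigr)=\sum_k\kappa(i,j,k)\overline{\kappa(i',j',k)} .
\]
\end{defn}

\begin{prop}\label{resol}
Each finite deep place has a resolution with $\nu(\cK_v)\ll q^{\epsilon c_v}\eta_v$.

If $v\in S_2$, the $U_i,V_j$ are group elements, and $\cK_v=\cK_v^0+\cK_v^1$ with $\nu(\cK_v^0)\ll q^{-1}$ and $\nu(\cK_v^1)\ll q^{-1/2}$. On the support of $\cK_v^1$ we have $\|U_{i'}^{-1}U_i\|=\|V_{j'}^{-1}V_j\|=q^2$.
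\end{prop}

\begin{proof}[Proof for $c=c_v\ge3$]
Let $u_1,u_2$ be fixed by $K(m)$, with $m=0$ outside $S_0$. Put $h=\lfloor c/3\rfloor$. Since $C_*$ is large, $h\ge\max(m,1)$. We have the orthogonal decomposition $u_3=\sum_\alpha\sP_\alpha u_3$ over the units $\alpha$ modulo $\p^h$. Fix $\alpha$ and put $v_3=\sP_\alpha u_3$.

The eigenspaces of $n(\p^{-h})$ in $\cV_h$ are lines. By Lemma \ref{kirfin}, $\bn(\p^{c-h})$ commutes with this group on $\cV_h$. Hence there is a unit $\beta$ with
\[
n(b)v_3=\psi(\alpha b)v_3,\qquad\bn(\varpi^cb)v_3=\psi(\beta b)v_3\qquad(b\in\p^{-h}).
\]
Put $v_1=\sP_{-\alpha}u_1$ and $v_2=a(\Delta_v)\bar\sP_{-\beta}u_2$. The vector $a(\Delta_v)u_2$ is fixed by $n(\p^{-h})$. By \eqref{comm} and the $n(\oo)$-invariance of $u_1$, the vector $v_1$ is fixed by $\bn(\p^{2h})\supseteq\bn(\p^{c-h})$. Averaging first over $n(\p^{-h})$ and then over $\bn(\p^{c-h})$, we find
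\begin{equation}\label{transfer}
\Lambda(u_1,a(\Delta_v)u_2,v_3)=\Lambda(v_1,v_2,v_3).
\end{equation}
Let $\gamma\ll q^{(-1/2+\epsilon)h}$ be the factor in Proposition \ref{L4}(1). Divide the two projections by $\gamma$ and sum \eqref{transfer} over $\alpha$. This is a resolution whose matrix has at most $q^h$ nonzero entries, each equal to $\gamma^4$. So $\nu(\cK_v)\le q^h\gamma^4\ll q^{-h+\epsilon c}$. This suffices if $v\in S_0$ or $c\not\equiv2\pmod3$.

Now let $v\notin S_0$ and $c=3h+2$. For $s,t\in\oo$ put $n_s=n(s\varpi^{-h-1})$, $\bn_t=\bn(t\varpi^{2h+1})$ and
\[
v_1^s=\psi(\alpha s\varpi^{-h-1})n_sv_1,\quad
v_2^t=\psi(\beta t\varpi^{-h-1})\bn_tv_2,\quad
v_3^s=\psi(-\alpha s\varpi^{-h-1})n_sv_3 .
\]
These vectors depend only on $s,t\in\kk$. We claim that, with $\mu=-\beta/\alpha$,
\begin{equation}\label{heis}
\bn_tv_1=v_1,\qquad n_sv_2^t=\psi_0(\beta st^2)v_2^t,\qquad\bn_tv_3\in\mathbb C\,v_3^{\mu t}.
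\end{equation}
The first relation was shown above. By the symmetric argument $v_2$ is fixed by $n(\p^{2h-c})$, and it is also fixed by diagonal matrices with entries in $1+\p^h$. The second relation now follows from \eqref{comm}, because $x/\delta\equiv x-st^2\varpi^{c-1}\pmod{\p^c}$ there.

For the third, apply Lemma \ref{kirfin} with $l=h+1$. It shows that $\bn_tv_3$ lies in $\cV_{h+1}$ and has the same $n(\p^{-h})$-character as $v_3$. This eigenspace has the basis $v_3^r$, $r\in\kk$, and $a(1+e\varpi^h)$ acts on $v_3^r$ by $\psi_0(\alpha re)$. It acts on $\bn_tv_3$ by $\psi_0(-\beta te)$, since $a(y)\bn(x)=\bn(x/y)a(y)$. This proves \eqref{heis}.

Apply $\bn_t$ and then $n_s$ to $(v_1,v_2,v_3)$, and average. For certain $\varepsilon_t$ of modulus $1$ we get
\[
\Lambda(v_1,v_2,v_3)=q^{-3/2}\sum_{s,t\in\kk}\varepsilon_t\,\psi_0(\beta st^2)\,\Lambda\bigl(v_1^s,v_2^t,q^{-1/2}v_3^{s+\mu t}\bigr).
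\]
(This is a finite analogue of the oscillatory forms in \cite{CLTT}.) Summing over $\alpha$ gives a resolution with $i=(\alpha,s)$, $j=(\alpha,t)$ and $k=(\alpha,r)$. A nonzero entry of its matrix has $t'=t+e$ and $s'=s-\mu e$ for some $e\in\kk$. So the matrix is a sum of $q\times q$ blocks indexed by $(\alpha,e)$. Up to factors of modulus $1$ on rows and columns, such a block is $\gamma^4q^{-3}(\psi_0(-2\beta est))_{s,t}$. As $q$ is odd, its size is $\gamma^4q^{-3/2}$ for $e\ne0$, and $\gamma^4q^{-1}$ for $e=0$. Hence $\nu(\cK_v)\le2q^{h-1/2}\gamma^4\ll q^{\epsilon c}\eta_v$.
\end{proof}

\subsection{Conductor exponent two}
It remains to prove Proposition \ref{resol} for $v\in S_2$. Here $q$ is odd and all central characters are unramified. Let $G=\mathrm{PGL}_2(\kk)$ act on $\mathbb P^1=\mathbb P^1(\kk)$, and let $T$ be its diagonal torus. Call an irreducible representation $\tau$ of $G$ \emph{regular} if it has a nonzero $T$-fixed vector but no nonzero Borel-fixed vector.

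We recall some facts from \cite{PS}. The regular representations are the irreducible principal series, the cuspidal representations and the quadratic twist of Steinberg. Each is attached to an \'etale quadratic algebra $E/\kk$ and a nontrivial character $\chi$ of $E^*/\kk^*$. Let $e_1\in\tau$ be a unit vector with $n(b)e_1=\psi_0(b)e_1$, and put $e_\alpha=a(1/\alpha)e_1$. Then $\tau^T$ is spanned by $\sum_{\alpha\in\kk^*}e_\alpha$, and the Bessel function is
\begin{equation}\label{bessel}
\ip{we_\beta,e_\alpha}=\pm q^{-1}\sum_{\Nm x=\alpha\beta}\chi(x)\psi_0(\tr x),
\end{equation}
with a sign depending only on $\tau$. The space $\ell^2(G/T)$ is the sum of the trivial representation, two copies of Steinberg, and one copy of each regular representation.

Let $z\in\tau^T$ be a unit vector. Put $z^{x,y}=gz$ when $(x,y)=(g0,g\infty)$, and $z^{x,x}=0$. Then $z^{y,x}=\pm z^{x,y}$ with a fixed sign. Also $\sum_yz^{x,y}=0$, since this sum is fixed by a Borel subgroup. That subgroup is doubly transitive on the points other than $x$. Therefore, for $x\ne y$ and $x'\ne y'$,
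\begin{equation}\label{share}
|\ip{z^{x,y},z^{x',y'}}|=1/(q-1)\quad\text{if $\{x,y\}$ and $\{x',y'\}$ share exactly one point.}
\end{equation}

\begin{lem}\label{sixj}
The matrix $J((x,x'),(y,y'))=\ip{z^{x,y},z^{x',y'}}$, with $x\ne x'$ and $y\ne y'$, has operator norm $O(q^{1/2})$.
\end{lem}
\begin{proof}
The matrix $J$ commutes with $G$ on $\ell^2(G/T)$. The trivial and Steinberg components consist of the functions $f(y)+f'(y')$ with $\sum f=0$. Such a function has squared norm at least $(q-1)(\|f\|^2+\|f'\|^2)$. The image of $f(y)$ is
\[
-\sum_yf(y)\ip{z^{x,y},z^{x',y}}\ll q^{-1/2}\|f\|
\]
by \eqref{share}, and similarly for $f'$. So $J$ has norm $O(1)$ on these components.

On a regular component $\tilde\tau$, with data $\tilde z,\tilde E,\tilde\chi$, the matrix acts by a scalar $\lambda$. Apply it to $(y,y')\mapsto\ip{\tilde z^{\infty,0},\tilde z^{y,y'}}$ and evaluate at $(\infty,0)$. This gives
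\[
\bar\lambda=\sum_{y\ne y'}\ip{z^{0,y'},z^{\infty,y}}\ip{\tilde z^{y,y'},\tilde z^{\infty,0}} .
\]
The terms where $y$ or $y'$ lies in $\{0,\infty\}$ contribute $O(1)$, by \eqref{share}. Put $\phi(u)=\ip{z^{0,1},z^{\infty,u}}$, and define $\tilde\phi$ likewise. Each remaining term is $\phi(u)\tilde\phi(u/(u-1))$ with $u=y/y'$. The map $x\mapsto1-x$ shows that $\phi(1-u)=\pm\phi(u)$, and similarly for $\tilde\phi$. Replacing $u$ by $1-u$, we obtain
\[
\bar\lambda=\pm(q-1)\sum_{u\in\kk^*}\phi(u)\tilde\phi(1/u)+O(1).
\]
Since $z^{0,1}=wn(-1)z^{\infty,0}$ and $z^{\infty,u}=n(u)z^{\infty,0}$, formula \eqref{bessel} gives
\[
\phi(u)=\frac{\pm1}{q(q-1)}\sum_{u\Nm x=y_1y_2}\chi(x)\psi_0(\tr x-y_1-y_2),
\]
where all variables are invertible. Hence $\lambda\ll q^{-3}|\mathcal H|+1$, with
\[
\mathcal H=\sum_{\Nm x\,\Nm\tilde x=y_1y_2y_3y_4}\chi(x)\tilde\chi(\tilde x)\,\psi_0(\tr x+\tr\tilde x-y_1-y_2-y_3-y_4).
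\]

This is the sum of the trace function of a rank one sheaf of weight zero on a torus of dimension $7$. Over the quadratic extension of $\kk$ both algebras split. The compactly supported cohomology then becomes the fibre at $1$ of a hypergeometric complex of type $(4,4)$, with four nontrivial characters above and four trivial characters below. When the two lists of characters are disjoint, Katz \cite[Theorem 8.4.2]{Ka} shows that this complex is a shifted middle extension sheaf of generic rank $4$. Thus every fibre has cohomology only in degree $7$, of dimension at most $4$. Deligne's theorem \cite{De} gives $|\mathcal H|\le4q^{7/2}$, and so $\lambda\ll q^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{resol} for $v\in S_2$]
The vector $z=a(\varpi)u_3$ spans the space fixed by the preimage of $T$ in $K$. It therefore generates an irreducible representation $\tau$ of $G$, which is regular because $c_v=2$. The vectors $a(\varpi)u_1$ and $a(\varpi^{-1})u_2$ are fixed by the stabilizers of $0$ and $\infty$ respectively. Put $U_x=k_xa(\varpi)$ and $V_y=k_y'a(\varpi^{-1})$, where $k_x,k'_y\in K$ satisfy $k_x0=x$ and $k'_y\infty=y$. Translating by $a(\varpi)$ and averaging over $K$ gives
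\[
\Lambda(u_1,a(\varpi^{-2})u_2,u_3)=\frac1{q(q+1)}\sum_{x,y\in\mathbb P^1}\Lambda(U_xu_1,V_yu_2,z^{x,y}).
\]
Expand $z^{x,y}$ in an orthogonal basis $z_k$ of $\tau$ with $\|z_k\|^2=1/\dim\tau$. We get a resolution with
\[
\cK_v((x,x'),(y,y'))=\frac{\dim\tau}{q^2(q+1)^2}\ip{z^{x,y},z^{x',y'}} .
\]
Let $\cK_v^0$ consist of the entries with $x=x'$ or $y=y'$. By \eqref{share} their moduli sum to $O(q^{-1})$. The remaining matrix $\cK_v^1$ has size $\ll q^{-3}\cdot q^2\cdot q^{1/2}$ by Lemma \ref{sixj}. The last assertion holds because distinct neighbours of a vertex in the Bruhat--Tits tree are at distance $2$.
\end{proof}

\subsection{Proof of Proposition \ref{global}}
By Lemma \ref{arch} it is enough to bound $|\I'|^2$, with $\eta'=C_\infty^{1/3}\eta$ in place of $\eta$. Apply the resolutions at all finite deep places, and let $i,j,k$ now denote multi-indices. Put $F_i=U_if_1'$, $G_j=V_jf_2'$ and $a_\cM=\prod_{v\mid\cM}a(\Delta_v)$. Then
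\[
\I'=\sum_k\int_X\Psi_kZ_k,\qquad\Psi_k=\sum_{i,j}\kappa(i,j,k)\,F_i\cdot a_\cM G_j,
\]
where $\|F_i\|_4,\|G_j\|_4\le1$, and the $Z_k\in\pi_3^\D$ satisfy $\sum\|Z_k\|_2^2\le1$.

Let $g$ be supported outside $S$, with $\|g\|\le C^{O(1)}$. Put $\xi_{ii'}=gF_i\cdot\overline{F_{i'}}$ and $\zeta_{jj'}=gG_j\cdot\overline{G_{j'}}$. These functions have $L^2$ norm at most $1$ and are spherical at $\cM$. With $\cK=\bigotimes\cK_v$,
\begin{equation}\label{corr}
\mathcal C(g):=\sum_k\ip{g\Psi_k,\Psi_k}=\sum\cK((i,i'),(j,j'))\int_X\xi_{ii'}\cdot a_\cM\zeta_{jj'} .
\end{equation}
Write $\cK=\sum_{Q\subseteq S_2}\cK_Q$, where $\cK_Q$ has the factor $\cK_v^1$ at $v\in Q$ and $\cK_v^0$ at $v\in S_2\setminus Q$. With $B_Q=\prod_{v\in Q}q_v$, we have
\begin{equation}\label{nuQ}
\nu(\cK_Q)\ll C^\epsilon\eta'(B_Q/B)^{1/2}.
\end{equation}

\emph{Step 1: a second regrouping.} For $v\mid\cM$, let $A_v$ and $T_v$ be the averaging operators over $Ka(\varpi)K$ and $Ka(\varpi^2)K$, acting on the $\cM$-spherical vectors of $L^2(X)$. They are real, self-adjoint and commute, and $(q+1)A_v^2=qT_v+1$. Hence both $A_v^2$ and $|T_v|$ are at most $T_v+2/q$. For squarefree $\mathfrak r\mid\cM$ of norm $r$, put $\Omega_{\mathfrak r}=\prod_{v\mid\mathfrak r}(T_v+2/q_v)$. We claim that on the nonzero rows of $\cK_Q$
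\begin{equation}\label{reflect}
\ip{\Omega_{\mathfrak r}\xi_{ii'},\xi_{ii'}}\ll C^\epsilon\bigl(r^{-1}+(\|g\|B_Q^2)^{-1/2+\theta}\bigr),
\end{equation}
and similarly for $\zeta_{jj'}$.

For $\mathfrak e\mid\mathfrak r$ of norm $e$, let $\gamma=\prod_{v\mid\mathfrak e}a(\varpi^2)$. The left side of \eqref{reflect} is a sum over $\mathfrak e$ of the quantities
\[
\ip{\gamma\xi_{ii'},\xi_{ii'}}=\bigl\langle g(\gamma F_i\cdot\overline{F_i}),\ \gamma F_{i'}\cdot\overline{F_{i'}}\bigr\rangle,
\]
with coefficients $O(C^\epsilon e/r)$. At $v\in Q$ the two functions on the right are translates of spherical functions by $U_i$ and $U_{i'}$, and $\|U_{i'}^{-1}U_i\|=q^2$. So Lemma \ref{gap} bounds this inner product by $C^\epsilon(e^{-2+4\theta}+(\|g\|B_Q^2)^{-1/2+\theta})$, the first term coming from the characters. Since $4\theta<1$, \eqref{reflect} follows.

\emph{Step 2: proof of (2).} Let $\cM=\mathfrak r^2$ and $g=1$. In \eqref{corr} we may replace $a_\cM$ by $\prod_{v\mid\mathfrak r}T_v$. This operator is $\Omega_{\mathfrak r}^{1/2}Y\Omega_{\mathfrak r}^{1/2}$ with $\|Y\|\le1$. By \eqref{nu}, \eqref{nuQ} and \eqref{reflect},
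\[
|\I'|^2\le\mathcal C(1)\ll C^\epsilon\eta'\sum_Q(B_Q/B)^{1/2}\bigl(r^{-1}+B_Q^{-1+2\theta}\bigr)\ll C^\epsilon\eta'(r^{-1}+B^{-1/2}).
\]

\emph{Step 3: proof of (1).} Replacing $L$ by $LC^\epsilon$, we may assume $L\ge C^\epsilon$, and we may assume that $C$ is large. Let $\|g\|\ll L^4$. By Lemma \ref{gap}, the characters contribute $O(C^\epsilon\eta'|\Xi_1(g)\Xi_2(g)|)$ to \eqref{corr}. For the rest, write $\cM=\cM_0\cM_1\cM_2$, and replace $a_{\cM_1},a_{\cM_2}$ by the corresponding products of the $A_v$. Apply the first product to $\xi_{ii'}$ and the second to $\zeta_{jj'}$. By \eqref{reflect}, the resulting squared norms are
\[
\ll C^\epsilon(M_l^{-1}+\|g\|^{-1/2+\theta})\ll C^\epsilon M_l^{-1}L^2\|g\|^{-1/2}\qquad(l=1,2),
\]
since $M_l\le L^{2-4\theta}$. On the complement of the characters, the spherical average of $a_{\cM_0}$ has norm $\ll(\Nm\cM_0)^{-1/2+\theta+\epsilon}$ by Lemma \ref{gap}. So \eqref{nu} gives
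\begin{equation}\label{Cg}
\mathcal C(g)\ll C^\epsilon\eta'\bigl(|\Xi_1(g)\Xi_2(g)|+\Theta L^2\|g\|^{-1/2}\bigr),\qquad\Theta=M^{-1/2+\theta}(M_1M_2)^{-\theta}.
\end{equation}

We now amplify as in \cite{Ve,Hu}. Let $\mathcal L$ be the set of places outside $S$ with $L\le q\le2L$ at which the Hecke eigenvalues of $\pi_1,\pi_2$ have modulus at most $\log L$. By the Rankin--Selberg bound, the last condition excludes $O(L/\log^2L)$ places. So $|\mathcal L|\gg L/\log L$.

For $v\in\mathcal L$ and $j=1,2$, let $\sigma_{v,j}$ be $q^{-j/2}$ times Haar measure on $Ka(\varpi^j)K$. Its transpose acts on every $Z_k$ by the same scalar $\lambda_j$. The Hecke relation gives $|\lambda_1^2-\lambda_2|=1+1/q$, so $|\lambda_j|\ge1/2$ for some $j=j(v)$. Hence a combination $\sigma=\sum_vx_v\sigma_{v,j(v)}$ with $|x_v|=1$ has eigenvalue at least $|\mathcal L|/2$. By Cauchy--Schwarz,
\[
|\mathcal L|^2|\I'|^2\ll\sum_k\|\sigma\Psi_k\|_2^2\le\iint|\mathcal C(g'^{-1}g)|\,d|\sigma|(g)\,d|\sigma|(g').
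\]
For $h=g'^{-1}g$ in this integral, \eqref{macd} and the choice of $\mathcal L$ give $\Xi_1(h)\Xi_2(h)\ll C^\epsilon\|h\|^{-1}$. Two distinct places contribute $O(1/L)$ to the integral of $\|h\|^{-1}$, and $O(1)$ to that of $\|h\|^{-1/2}$. A single place contributes $O(1)$ to each, because a sphere of radius $j$ in the tree contains $O(q^{j+e})$ pairs at distance $2e$. So \eqref{Cg} bounds the double integral by $C^\epsilon\eta'(L+L^4\Theta)$. This proves (1). \qed

\section{Lower bounds for the local integrals}

In this section $I_v$ is the local integral of the vectors $u_1,a(\Delta_v)u_2,u_3$ of \S\ref{test}.

\begin{prop}\label{lower}
If $v\in S$ is not shallow, then the integral $I_v$, taken over $F_v^*\backslash\GL_2(F_v)$, satisfies $|I_v|\gg C_v^{-1}$. In particular $\D$ splits at $v$.
\end{prop}
The second statement follows from the first and the dichotomy of \cite{Pr,Lo}.

\subsection{Finite places}
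If $c_v\ge2\max(c(\pi_{1,v}),c(\pi_{2,v}),1)$, then \cite[Theorem 4.1]{Hu} states that
\[
I_v=\frac{(1-\lambda_1)(1-\lambda_2)}{(q+1)q^{c_v-1}} .
\]
Here $\lambda_i\in\{0,-1/q,-1/(q-1)\}$ if $\pi_{i,v}$ is ramified. Otherwise $1-\lambda_i=(q+q^{-1}-z-z^{-1})/(q+1)$, where $z$ is the ratio of the Satake parameters. This is bounded away from zero because $|z|^{\pm1}\le q^{2\theta}$.

The only other case is $v\notin S_0$ and $c_v=1$. After unramified twists with product $1$, all central characters are trivial and $\pi_{3,v}$ is an unramified twist of Steinberg. Then $I_v\asymp q^{-1}$ by \cite{Wo}; see also \cite[\S5]{Hu}.

\subsection{Archimedean places}
Write $\Delta=\Delta_v$. We use the Haar measure $|y|^{-d}db\,d^\times y\,dx$ in the coordinates $n(b)a(y)\bn(x)$. It is enough to show that
\begin{equation}\label{limit}
|\Delta|^dI_v\longrightarrow\Bigl(\int W(y)^3d^\times y\Bigr)^2>0\qquad\text{as }|\Delta|\to\infty .
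\end{equation}
After replacing $x$ by $x/\Delta$, the left side is $\int\Phi_1\Phi_2\Phi_3\,|y|^{-d}db\,d^\times y\,dx$, where
\[
\Phi_i=\ip{n(b)a(y)\bn(x/\Delta)u_i,u_i}\quad(i=1,3),\qquad
\Phi_2=\ip{n(b/\Delta)a(y)\bn(x)u_2,u_2}.
\]

A matrix coefficient of $\pi_{i,v}$ is bounded by Sobolev norms times $\Xi^{1-2\theta}$, uniformly in the representation, where $\Xi$ is the Harish-Chandra function \cite[\S2.5]{MV}. Our vectors have Sobolev norms $|\Delta|^{O(1)}$, by Lemma \ref{kirinf} in the case of $u_3$. Since $3(1-2\theta)>2$, the elements of norm greater than $|\Delta|^A$ contribute $o(1)$ for a large fixed $A$. The remaining region has volume $|\Delta|^{O(1)}$. We may discard any part of it where $\Phi_1\Phi_2\ll_j|\Delta|^{-j}$ for all $j$.

Integrate by parts along the diagonal torus, using the Kirillov model for $\Phi_1$ and the opposite model for $\Phi_2$. The $j$-th torus derivatives of $\bn(x/\Delta)u_1$ have norm $O((1+|x/\Delta|)^j)$, and similarly for $n(-b/\Delta)u_2$. So
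\[
\Phi_1\ll_j\Bigl(\frac{1+|x/\Delta|}{1+|b|}\Bigr)^j,\qquad
\Phi_2\ll_j\Bigl(\frac{1+|b/\Delta|}{1+|x|}\Bigr)^j .
\]
We may therefore assume $|b|,|x|\le|\Delta|^{1/2}$. In that range $\Phi_1\Phi_2\ll_j(1+|b|)^{-j}(1+|x|)^{-j}$. Next expand $\bn(x/\Delta)u_1$ by Taylor's formula, with remainder $O(|\Delta|^{-j/2})$. By Lemma \ref{kirinf} the polynomial terms are supported in the support of $W$. So we may also restrict $y$ to a fixed compact set. Dominated convergence now applies.

For fixed $x$, differentiate $\bn((1-t)x/\Delta)[\psi(tx/\cdot)W]$ with respect to $t$ in $\pi_{3,v}$. Lemma \ref{kirinf} shows that $\bn(x/\Delta)u_3=\psi(x/\cdot)W+O_x(|\Delta|^{-1})$ in $L^2$. Put $H_y(t)=W(ty)W(t)$. The pointwise limits of $\Phi_1,\Phi_2,\Phi_3$ are then
\[
\int\psi(bt)H_y(t)\,d^\times t,\qquad
\int\psi\Bigl(\frac x{ty}\Bigr)H_y(t)\,d^\times t,\qquad
\int\psi\Bigl(bt+\frac x{ty}\Bigr)H_y(t)\,d^\times t .
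\]
Fix $t$ in the third integral. Fourier inversion in $b$ gives $|t|^{-d}H_y(-t)$, and in $x$ it gives $|ty|^dH_y(-t)$. As $W$ is even, the limit is $\iint H_y(t)^3d^\times t\,d^\times y$. This proves \eqref{limit} and Proposition \ref{lower}.

\subsection{Shallow places}
Here we use the compactness argument of \cite{Wo,Hu}.

\begin{lem}\label{shallow}
At a shallow place there are smooth unit vectors $u_i\in\pi_{i,v}^\D$ with $|I_v|\gg1$, where $u_1,u_2$ lie in a finite set independent of $\pi_3$.
\end{lem}
\begin{proof}
Only finitely many square-integrable representations have the given central character and bounded conductor. For each one that occurs, $I_v$ is not identically zero, by the choice of $\D$ and Ichino's formula.

Otherwise $\D_v$ is split, and $\pi_{3,v}$ lies in a compact family of unitary principal series with exponents at most $\theta$. For each member, $I_v$ is a nonzero multiple of the squared modulus of a local Rankin--Selberg integral. This is \cite[Lemma 3.4.2]{MV}, continued analytically in the parameters. So $I_v\ne0$ for some $u_1,u_2$ and some $u_3$ in a single type of the maximal compact subgroup. Extend $u_3$ to a flat section. The types have multiplicity one, so its normalized matrix coefficient can be computed with the $L^2$ pairing of the compact model. It is therefore continuous in the parameter, and it is $O(\Xi^{1-2\theta})$. Hence $I_v$ is continuous, and a finite subcover finishes the proof.
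\end{proof}

\section{Conclusion}

\begin{theo}\label{main}
Let $F$ be a number field. Let $\pi_1,\pi_2,\pi_3$ be unitary cuspidal automorphic representations of $\GL_2(\A_F)$ whose central characters have product $1$. Let $C$ be the analytic conductor of $\pi_3$, and define $\cW,\cN_j,N_j$ by \eqref{defW}. The following bounds hold with constants depending only on $F,\pi_1,\pi_2,\epsilon$.
\begin{enumerate}
\item For every $\pi_3$,
\[
L(\Pi,1/2)\ll C^\epsilon\,\cW\,N_1^{-25/192}.
\]
\item If $P\ge1$ and every prime factor of $\cN_1$ has norm at most $P$, then
\[
L(\Pi,1/2)\ll C^\epsilon\,\cW\,P^{7/32}N_1^{-200/1361}.
\]
\item If $\cN$ is squarefull and $r$ is the norm of a divisor of $\cN_2$, then
\[
L(\Pi,1/2)\ll C^\epsilon\,\cW\,\bigl(r^{-1/2}+rN_2^{-1/2}\bigr).
\]
\end{enumerate}
\end{theo}
\begin{proof}
By \eqref{ichino}, Proposition \ref{lower} and Lemma \ref{shallow}, we have $L(\Pi,1/2)\ll C^{1+\epsilon}|\I|^2$. Removing the primes of $S_0$ from $\cN_1$, $\cN_2$ and their divisors affects only the constants.

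For (1) and (2) take $\cM=\cN_1$, so that $C\eta\asymp\cW$, and apply Proposition \ref{global}(1). The choice $M_1=M_2=1$ and $L=M^{(1/2-\theta)/3}=M^{25/192}$ gives (1). For (2), define $L$ by $L^{3-4\theta+8\theta^2}=M^{1/2-\theta}$, that is, $L=M^{200/1361}$. Since $L^{4-8\theta}\le M$, we can build $\cM_1,\cM_2$ prime by prime with $L^{2-4\theta}/P\le M_1,M_2\le L^{2-4\theta}$. Both terms in the proposition are then at most $P^{2\theta}/L$.

For (3) let $\mathfrak r$ be the given divisor and take $\cM=\mathfrak r^2$. Then $C\eta\asymp\cW r^{1/2}$ and $B\asymp N_2/r$, and Proposition \ref{global}(2) applies.
\end{proof}

We finish by checking the consequences listed in the introduction. The exponent $\frac12\lceil4c/3\rceil$ exceeds $2c/3$ by $0$, $1/3$ or $1/6$ according as $c\equiv0$, $1$ or $2\pmod3$. It equals $1$ for $c=1$ and is at most $3c/4$ for $c\ge2$. If $\cN$ is squarefull and $\cN_2$ is smooth, take $r=N_2^{1/3}C^{o(1)}$ in (3). This saves $N_2^{1/6}$, which is exactly the excess over the Weyl exponent at the primes of $\cN_2$. Lastly, $200/1361>1/7$.

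\appendix
\section{The $L^4$ bound for frequency projections}

We prove Proposition \ref{L4}. Conjugation by $w$ reduces the statements for $\bar\sP_\alpha$ to those for $\sP_\alpha$. The main point is that
\begin{equation}\label{biorth}
z_1+z_2=z_3+z_4\quad\Longrightarrow\quad z_1^2+z_2^2-z_3^2-z_4^2=2(z_1-z_3)(z_1-z_4).
\end{equation}

\subsection{Finite places}
Put $Y(h)=\|\int_{\p^{-h}}\psi(-\alpha b)n(b)f\,db\|_4$. Let $r\ge1$ and $l=2r-1+v(2)$. We claim that
\begin{equation}\label{step}
Y(h)\le2^{1/4}q^{r/2}Y(h-r)\qquad\text{if }h\ge l+\max(l,m).
\end{equation}
Split the integral as $\sum_If_I$ over the cosets $I$ of $\p^{r-h}$. Translation shows that $\|f_I\|_4=Y(h-r)$. Let $g=a(1+s)\bn(x)$ with $s\in\p^{h-l}$ and $x\in\p^{2h-l}$. By \eqref{comm}, $gn(b)f=n(b^*)f$ with $b^*=(1+s)b/(1+bx)$. The map $b\mapsto b^*$ preserves each $I$ and its measure. Since $h\ge2l$, we have $b\equiv b^*-sb^*+xb^{*2}\pmod\oo$. Hence
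\[
gf_I=\int_I\psi(-\alpha b)\,\psi(\alpha(sb-xb^2))\,n(b)f\,db .
\]
The integral $\int_Xf_{I_1}f_{I_2}\overline{f_{I_3}f_{I_4}}$ is unchanged by $g$. Average it over $s$ and $x$. It vanishes unless there are $z_i\in\varpi^hI_i$ with $z_1+z_2\equiv z_3+z_4$ and $z_1^2+z_2^2\equiv z_3^2+z_4^2$ modulo $\p^l$. By \eqref{biorth} this forces $\{I_1,I_2\}=\{I_3,I_4\}$. There are at most $2q^{2r}$ such quadruples, and H\"older's inequality gives \eqref{step}.

Take $r$ minimal with $q^{r\epsilon}\ge2$, and iterate \eqref{step} until $h<l+\max(l,m)$. If $r>1$, or $m>0$, or $q$ is even, the trivial bound $Y(h)\le q^h\|f\|_4$ now loses only an allowed constant. It remains to show that $Y(1)\ll q^{1/2}\|f\|_4$ when $m=0$ and $q$ is odd.

For $\phi:\kk\to\mathbb C$ put $U(y,z)=\sum_{x\ne z}\phi(x)\psi_0(y/(x-z))$. We first show
\begin{equation}\label{ff}
\sum_{y\in\kk^*,\ z\in\kk}|U(y,z)|^4\ll q^2\|\phi\|_2^4 .
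\end{equation}
This is clear for constant $\phi$, so assume $\sum\phi=0$. Let $\mathcal R(z,s)$ be the sum of $\phi(x)\overline{\phi(x')}$ over $x\ne x'$ with $(z-x)(z-x')=s(x'-x)$. Then
\[
|U(y,z)|^2=\sum_{x\ne z}|\phi(x)|^2+\sum_{s\ne0}\mathcal R(z,s)\psi_0(y/s).
\]
By Plancherel in $y$, it suffices to prove $\sum|\mathcal R|^2\ll q\|\phi\|_2^4$. Put $\widehat{\mathcal R}(\mu,\lambda)=\sum\mathcal R(z,s)\psi_0(\mu z+\lambda s)$. For $\lambda=0$ this is $-q\|\phi\|_2^2\mathbf 1_{\mu=0}$. For $\lambda\ne0$, write $x=t-e/2$ and $x'=t+e/2$, and evaluate the Gauss sum in $z$. With $\chi_2$ the quadratic character,
\[
|\widehat{\mathcal R}(\mu,\lambda)|=q^{1/2}\Bigl|\sum_{t,e}\chi_2(e)\,\phi(x)\overline{\phi(x')}\,\psi_0\Bigl(\mu t-\frac{\mu^2+\lambda^2}{4\lambda}e\Bigr)\Bigr| .
\]
The map $(\mu,\lambda)\mapsto(\mu,(\mu^2+\lambda^2)/4\lambda)$ is at most two-to-one.  So $\sum|\widehat{\mathcal R}|^2\le3q^3\|\phi\|_2^4$, and \eqref{ff} follows.

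For $x=k0\in\mathbb P^1(\kk)$ with $k\in K$, put $f^x=ka(\varpi)f$. Translating by $a(\varpi)$ gives $Y(1)=\|\sum_{x\in\kk}\psi_0(-\alpha x)f^x\|_4$. For any $y\ne0$ and $z$, a further translation by $K$ turns this sum into
\[
f^\infty+\sum_{x\in\kk,\ x\ne z}\psi_0(y/(x-z))f^x .
\]
Apply \eqref{ff} at each point of $X$, with $\|\phi\|_2^4\le q\sum|\phi(x)|^4$, and integrate. Averaging over $y,z$ gives $Y(1)^4\ll q^2\|f\|_4^4$, as required.

\subsection{Archimedean places}
Let $\square=[0,1]^d\subset F_v$, and put
\[
Y(R)=\sup_\phi\Bigl\|\int_{R\square}\phi(b/R)\psi(-\alpha b)n(b)f\,db\Bigr\|_4,
\]
where $\phi$ runs over functions on $\square$ with supremum and Lipschitz constant at most $1$. By cutting $\hat\rho$ into unit cubes and translating, it suffices to show that $Y(R)\ll R^{d/2+\epsilon}\mathcal S(f)$.

Fix a large integer $J$, and let $R\ge J$. Put $Y'=Y(R/J)$ and $\mathcal E=R^{d/2}\mathcal S(f)$. Split $\square$ into $J^d$ equal cubes $I$, and the integral accordingly as $\sum f_I$. Then $\|f_I\|_4\le Y'$. For $s,x\in F_v$, let $f_I^{s,x}$ be the integral $f_I$ with the extra factor $\psi(\alpha(sb/R-xb^2/R^2))$. Put $\mu=1+|s|+|x|$. We claim that there is $g=g(s,x)$ with
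\begin{equation}\label{approx}
\|gf_I-f_I^{s,x}\|_4\ll\mu^2R^{d-1}\mathcal S(f)\le\mu^2\mathcal E\qquad\text{for all }I.
\end{equation}
If $\mu>R/10$ this is trivial with $g=1$. Otherwise take $g=a(1+s/R)\bn(x/R^2)$. By \eqref{comm}, $gn(b)=n(b^*)g'$ with $g'=1+O(\mu/R)$ and $b^*=(1+s/R)b/(1+bx/R^2)$. Thus $\|g'f-f\|_4\ll\mu\mathcal S(f)/R$. The substitution $b\mapsto b^*$ moves points by $O(\mu)$, has Jacobian $1+O(\mu/R)$, and satisfies
\[
b=b^*-sb^*/R+xb^{*2}/R^2+O(\mu^2/R).
\]
It changes the domain by a set of measure $O(\mu R^{d-1})$ and the weight by $O(\mu/R)$. This gives \eqref{approx}.

Apply $g(s,x)$ inside $\int_Xf_{I_1}f_{I_2}\overline{f_{I_3}f_{I_4}}$. Integrate against a Schwartz function of $(s,x)$ with integral $1$ whose Fourier support is sufficiently small in terms of $J$. By \eqref{approx} we may replace each $gf_I$ by $f_I^{s,x}$, with error $O_J(\mathcal E(Y'+\mathcal E)^3)$. The resulting integral vanishes unless there are $z_i\in I_i$ with
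\[
|z_1+z_2-z_3-z_4|\le J^{-2},\qquad|z_1^2+z_2^2-z_3^2-z_4^2|\le J^{-2}.
\]
By \eqref{biorth}, $z_1$ is then within $O(1/J)$ of $z_3$ or $z_4$. This leaves $O(J^{2d})$ quadruples, with an absolute constant. H\"older's and Young's inequalities now give
\[
Y(R)\le A_0J^{d/2}Y(R/J)+O_J(R^{d/2}\mathcal S(f)),
\]
with $A_0$ absolute. Choose $J$ so large that $A_0\le J^{\epsilon/2}$. Iterate until $R<J$, where the trivial bound applies. This gives $Y(R)\ll R^{d/2+\epsilon}\mathcal S(f)$ and completes the proof. \qed

\end{document}
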